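\documentclass[10pt]{amsart}

\usepackage{amsmath, amsthm, amssymb, enumerate}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Or}{\mathcal O}
\newcommand{\h}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\hF}{h_{\mathrm{Fal}}}
\newcommand{\adeg}{\widehat{\deg}\,}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
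\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{algo}[equation]{Algorithm}

\begin{document}

\title[Computing canonical models of Shimura curves in polynomial time]{Computing the canonical models of Shimura curves\\ in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shimura curves are algebraic curves over totally real fields, but they have no $q$-expansions from which to read their equations. Their cohomology can be computed efficiently by work of Greenberg--Voight and Ba\"it--Page, whereas equations have been obtained only in special cases or by numerical methods without proof. We give a deterministic algorithm that computes the canonical model in time polynomial in the discriminants and the level, uniformly in the base field and its degree. For Eichler orders this is polynomial in the genus~$g$, and we prove that the Faltings height is $O(g\log(g+2))$. As an application, we compute ring class fields of CM fields of arbitrary degree in time polynomial in the discriminant and the conductor.
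\end{abstract}

\maketitle

\section{Introduction}

Explicit equations are the starting point for most arithmetic questions about a curve: one needs them to look for rational points, to reduce modulo primes, or to write down the number fields generated by special points. For modular curves they come from $q$-expansions. Shimura curves play the same role for Hilbert modular forms, and Shimura proved that they have canonical models over totally real fields \cite{Shimura}. But they have no cusps, and finding these models is a long-standing problem \cite{Elkies}.

What can be computed efficiently on a Shimura curve is its topology. Starting from a fundamental domain \cite{Rickards}, Greenberg and Voight \cite{GV} obtain Hecke eigenvalues from the cohomology, and Ba\"it and Page \cite{BP} recently showed that a basis of the cohomology can be found from the fundamental domain in quasi-linear time. These computations do not see the algebraic curve. Equations have been determined in small genus and in hyperelliptic cases, using coverings, $p$-adic uniformisation or Borcherds products \cite{Elkies,Sijsling,Molina,GY,AH}. The general methods, such as those of Voight and Willis \cite{VW} and Franc and Masdeu \cite{FM}, approximate modular forms and then guess algebraic numbers. To turn such a method into an algorithm with a running time, three things are missing: a bound on the numerical error, a bound on the heights of the numbers to be recognised, and a way to single out the canonical model among its twists. When the quaternion algebra is fixed, a theorem of Javanpeykar \cite{Javanpeykar} bounds the height polynomially in the level, with constants depending on a Belyi map for the curve of level one.

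In this work we supply these three ingredients, uniformly in all the data. Let $F$ be a totally real field of discriminant $d_F$, and let $B$ be a division quaternion algebra over $F$ of discriminant $\fD$, split at exactly one real place. A level structure $U$ of level $\fN$ for the group $B^\times/F^\times$ defines a Shimura curve $X_U$ over $F$ (see Section~\ref{subsec:shimura}). We put
\[
  \Delta=2\,d_F\Nm(\fD\fN).
\]
Our main result is proved in Section~\ref{sec:algos} (see Theorem~\ref{thm:model} for a more precise form).

\begin{thm}\label{thm:intromodel}
There is a deterministic algorithm which, on input $F$, a maximal order of $B$ and $U$, returns an irreducible polynomial $\Phi\in F[x,y]$ such that the curve $\Phi=0$ is birational over $F$ to the canonical model $X_U$. It uses $\Delta^{O(1)}$ bit operations, where the implied constant is absolute.
\end{thm}

The theorem is unconditional, and the degree of $F$ is not fixed. When $U$ comes from an Eichler order, $\Delta$ is bounded by a fixed power of $g+2$, where $g$ is the genus of a geometric component (Section~\ref{subsec:eichler}). The running time is then polynomial in the genus.

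As in the work of Couveignes and Edixhoven \cite{EC}, we combine approximations with height bounds. The main idea is that a single CM point can take the place of the cusp. A formula of Yuan and Zhang \cite{YZ} gives the height of the cotangent line at that point, and we show that this one number controls all the Taylor coefficients of all holomorphic differentials. Using many CM points instead of one, we obtain the following bound in Section~\ref{sec:heights}.

\begin{thm}\label{thm:introheight}
A geometric component of $X_U$ of genus $g\ge1$ has stable Faltings height at most $Cg\log\Delta$, where $C$ is an absolute constant. For Eichler orders, the height is therefore $O(g\log(g+2))$.
\end{thm}

This is the order of magnitude found by Jorgenson and Kramer \cite{JK} for the modular curves $X_0(N)$. The idea of evaluating integral forms at CM points and applying the Yuan--Zhang formula is due to Pasten \cite{Pasten}, who used it in his study of heights of elliptic curves. The evaluation arguments are those of Arakelov and Bost, and we pass to covers with a lemma of Lenstra, as in \cite{Javanpeykar}. The self-intersection of the Hodge bundle, a related invariant, was computed by Yuan \cite{Yuan}.

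Our numerical step is a variant of the method of \cite{VW}, whose stability we deduce from the spectral gap. For the descent to $F$, in Section~\ref{sec:descent}, we use the principle, going back to Ihara \cite{Ihara}, that the symmetries of the tower of Shimura curves determine its field of definition. We show that one cover of polynomial degree is already rigid enough, and that the function field of $X_U$ can be built from its Wronskians. No class field has to be computed in advance, so class fields come out as a consequence.

\begin{cor}\label{cor:classfield}
There is a deterministic algorithm which, on input a CM field $E$ with real subfield $F\ne\Q$ and a nonzero ideal $\ff$ of $\Z_F$, computes the class field of $E$ attached to the group $\Pic(\Z_F+\ff\Z_E)/\Pic(\Z_F)$ in time $(d_E\Nm\ff)^{O(1)}$, where the implied constant is absolute.
\end{cor}

For instance, this gives the Hilbert class field of $E$ when $F$ has class number one.

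Let us state the limits of these results. The group $B^\times/F^\times$ is the one relevant to forms with trivial central character. It gives the usual curves $X_0^{\fD}(\fN)$ when $F$ has class number one, and their quotients by the class group of $F$ in general. We do not treat the curves for $B^\times$ on which the centre acts nontrivially. We have not estimated the exponent in Theorem~\ref{thm:intromodel}, which is certainly large, and we have not implemented the algorithm.

\subsection*{Notations and conventions}
All implied constants are absolute. A quantity is \emph{polynomially bounded} if its absolute value is at most $\Delta^{O(1)}$, and \emph{polynomial time} has the corresponding meaning. We write $n=[F:\Q]$. By Minkowski's bound $n=O(\log\Delta)$, so that $2^{O(n)}$ is polynomially bounded. An element of $F$ is \emph{small} if all its conjugates are at most $\Delta^{O(1/n)}$ in absolute value. The sum and the product of two small elements are small, and a small element has polynomially bounded norm. All our arguments remain valid if $\Delta$ is replaced by a larger number. We write $d_k$ for the absolute value of the discriminant of a number field $k$, and $\h$ for the upper half-plane, with hyperbolic distance $d$. A hat denotes finite ad\`eles or profinite completion, and a superscript $1$ denotes elements of reduced norm~$1$. The height of an algebraic number is its absolute logarithmic Weil height.

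\section{Preliminaries}

\subsection{Shimura curves.}\label{subsec:shimura}
General references for this section are \cite{Shimura,Carayol,Voight} and \cite[Section 3.1]{YZZ}. We view $F$ as a subfield of $\R$ through the real place $\tau$ at which $B$ splits, and we fix a maximal order $\Or\subset B$. Let $G_+\subset\PSL_2(\R)$ be the group of elements of $B^\times/F^\times$ of positive reduced norm, and let $\hat G=\hat B^\times/\hat F^\times$. The normaliser $K=\prod K_\fp$ of $\hat\Or$ in $\hat G$ is compact. We have $K_\fp\simeq\PGL_2(\Z_{F,\fp})$ if $\fp\nmid\fD$, and $K_\fp=B_\fp^\times/F_\fp^\times$ otherwise.

For a nonzero ideal $\fa\subset\Z_F$, let $U(\fa)$ be the kernel of the action of $K$ on $\Or/\fa\Or$ by conjugation, and let $\Gamma(\fa)=G_+\cap U(\fa)$. We will use that
\begin{equation}\label{eq:centre}
  \text{the centre of $\Or/\fa\Or$ is $\Z_F/\fa$.}
\end{equation}
This is clear at split primes. At a ramified prime, write $\Or_\fp=\Z_{F,\fp}[\theta]\oplus\Z_{F,\fp}[\theta]\,j$, where $\theta-\bar\theta$ is a unit and $j\theta=\bar\theta j$, and take commutators with $\theta$ and $j$.

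A \emph{level structure of level $\fN$} is a group $U$ with $U(\fN)\subset U\subset K$. For example, the units of an Eichler order of level $\fN_0$ in $\hat\Or$ give a level structure of level $\fD\fN_0$. The Shimura curve is
\[
  X_U(\C)=G_+\backslash(\h\times\hat G/U),
\]
and its component containing the points $[z,1]$ is $Y_U=(G_+\cap U)\backslash\h$. The canonical models have the following properties.
\begin{enumerate}[(S1)]
\item The curve $X_U$ is smooth, projective and connected over $F$, but not always geometrically connected. The maps between these curves induced by right translation are defined over $F$.
\item At another real place $\sigma$ of $F$, the complex points of $X_U$ have the same description, with $B$ replaced by the algebra of discriminant $\fD$ split at $\sigma$ and at no other real place.
\item Let $E\subset B$ be a CM quadratic extension of $F$ and let $z_0\in\h$ be the fixed point of $E^\times$. The point $[z_0,1]$ is algebraic. Its field of definition over $E$ is the class field attached to the subgroup of $\hat E^\times$ generated by $E^\times$ and the preimage of $U$.
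\end{enumerate}

\subsection{An auxiliary level.}\label{subsec:aux}
We do all our computations on one cover of $X_U$. Throughout the paper we put
\[
  \fM=72\,\fN^2,\qquad X=X_{U(\fM)},\qquad \Gamma=\Gamma(\fM),\qquad Y=\Gamma\backslash\h,\qquad V=H^0(Y,\Omega^1),
\]
and from now on $g$ denotes the genus of $Y$. The finite group $Q=K/U(\fM)$ acts on $X$ on the right. Let $Q^1$ be the image of $\hat\Or^1$ in $Q$. It is a normal subgroup, and by strong approximation it preserves each component of $X(\C)$ and is contained in the image of $\Gamma(1)$. The class of $\gamma\in\Gamma(1)$ acts on $Y$ as $\gamma^{-1}$.

\begin{lem}\label{lem:geometry}
The group $\Gamma$ is torsion-free, and the following hold.
\begin{enumerate}
\item The area of $Y$, its genus and the order of $Q$ are polynomially bounded.
\item Every Galois conjugate of $Y$ has injectivity radius at least $2^{-n-1}$.
\item The first nonzero Laplace eigenvalue of $Y$ is at least $3/16$, and the diameter of $Y$ is $O(\log\Delta)$.
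\item The curve $Y$ is not hyperelliptic.
\end{enumerate}
\end{lem}

\begin{proof}
The group $\Gamma(3)$ acts faithfully on the lattice $\Or$ and trivially modulo $3$, so it is torsion-free by Minkowski's lemma. The area of $\Or^1\backslash\h$ is
\begin{equation}\label{eq:area}
  8\pi\,\zeta_F(2)\,d_F^{3/2}(4\pi^2)^{-n}\prod_{\fp\mid\fD}(\Nm\fp-1),
\end{equation}
and $\#Q\le\Nm(\fM)^5$. This proves (1).

Let $\gamma\in\Gamma$ have translation length $\ell>0$. The trace of $\gamma$ acting on $\Or$ by conjugation is $\trd(\gamma)^2/\nrd(\gamma)\in\Z_F$. It equals $4\cosh^2(\ell/2)$, and its other conjugates lie in $[0,4]$. Subtracting $4$ and taking the norm gives $4^n\sinh^2(\ell/2)\ge1$. By (S2) the same arguments apply to the conjugates of $Y$, which proves (2).

The eigenvalue bound for congruence groups follows from the theorems of Jacquet--Langlands and Gelbart--Jacquet \cite{Vigneras}. In a closed surface of area $A$ and first eigenvalue $\lambda_1$, two sets of area $a$ are at distance $O(\lambda_1^{-1/2}\log(2A/a))$ by \cite{CGY}. Applying this to balls of radius $2^{-n-1}$ gives (3).

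Finally let $\fp\mid3$, and let $w\in\Or_\fp$ have trace zero and be nonzero modulo $\fp$. The element $(1+3w)/\sqrt{1+9\nrd(w)}$ has norm $1$ and is scalar modulo $3$ but not modulo $9$. By strong approximation $\Gamma(3)\ne\Gamma(9)$. As $U(3)/U(9)$ is a $3$-group, $\Gamma(3)/\Gamma$ contains an element of order $3$, and this element acts freely on $Y$. On a hyperelliptic curve, an automorphism of order $3$ fixes a point of the quotient line, hence also the points above it. This proves (4).
\end{proof}

\subsection{Small elements.}
The usual estimates from the geometry of numbers lose factors such as $n^n$, which need not be polynomially bounded. The next two lemmas avoid this loss.

\begin{lem}\label{lem:cube}
Let $\fa\subset\Z_F$ be a nonzero ideal and $L=64(d_F\Nm\fa)^{1/n}$. Every coset of $\fa$ meets every translate of the cube $(-L,L)^n$ in $F\otimes\R=\R^n$.
\end{lem}

\begin{proof}
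We apply the Poisson formula to the translates of $\prod_\sigma\max(0,1-|x_\sigma|/L)$. The Fourier transform of this function is $L^n$ at $0$ and at most $L^n\Theta(y)^{-2}$ at $y$, where $\Theta(y)=\prod_\sigma\max(1,L|y_\sigma|)$. It suffices to show that $\sum\Theta(y)^{-2}<1$, the sum being over the nonzero $y$ in the dual lattice of $\fa$. Such a $y$ has norm at least $(d_F\Nm\fa)^{-1}$. Therefore $\Theta(y)^{-1/2}\le8^{-n}$, and each half-open unit cube contains at most one of the points $Ly$. The second fact gives $\sum\Theta(y)^{-3/2}\le(2+2\zeta(3/2))^n<8^n$.
\end{proof}

\begin{lem}\label{lem:enum}
Let $T\ge1$ and $R\ge0$ be such that $T$ and $e^R$ are polynomially bounded, and let $z\in\h$ be an algebraic point of polynomially bounded bit size. One can list in polynomial time all $\alpha\in\Or$ such that
\[
  0<\sigma(\nrd\alpha)\le T^{1/n}\ \text{ for every real place }\sigma,\qquad d(z,\alpha z)\le R.
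\]
In particular, one can list in polynomial time all $\gamma\in\Gamma(1)$ with $d(z,\gamma z)\le R$.
\end{lem}

\begin{proof}
Conjugate the splitting of $B$ at $\tau$ so that $z=i$, and let $\|x\|^2$ be half the sum of the squares of the entries of $x$. Then $\|x\|^2\ge|\det x|$, and $\|x\|^2=\det x\cdot\cosh d(z,xz)$ if $\det x>0$. Consider the positive definite form
\[
  \mathsf q(x)=\|x\|^2/\cosh R+\sum_{\sigma\ne\tau}\sigma(\nrd x).
\]
The wanted elements satisfy $\mathsf q\le nT^{1/n}$. Since $B$ is a division algebra, the inequality of arithmetic and geometric means gives $\mathsf q\ge n(\cosh R)^{-1/n}$ on $\Or\setminus\{0\}$. By a packing argument, at most $5^{4n}(T\cosh R)^2$ elements of $\Or$ satisfy $\mathsf q\le4nT^{1/n}$. The points of a lattice of rank $4n$ in an ellipsoid can be listed deterministically at a cost of $2^{O(n)}$ per point, up to a polynomial in the size of the input \cite{DPV}. We apply this to a rational approximation of $\mathsf q$ and test the conditions exactly.

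Now let $\alpha\in B^\times$ represent an element of $\Gamma(1)$ and let $\fa=\{c\in F: c\alpha\in\Or\}$. The ideal $\fa^2\nrd(\alpha)$ divides $\fD$. By Minkowski's theorem there is a nonzero $c\in\fa$ with $\sigma(c^2\nrd\alpha)\le\Delta^{1/n}$ for all $\sigma$. The last assertion follows by taking $T=\Delta$ and keeping the elements that normalise $\Or$.
\end{proof}

\subsection{CM fields.}

\begin{defn}
A CM quadratic extension $E\subset B$ of $F$ is \emph{admissible} if $\Z_E\subset\Or$, if $E/F$ is unramified at the primes dividing $\fD$, and if $d_E$ is polynomially bounded. We write $\chi_E$ for the quadratic character of $E/F$.
\end{defn}

\begin{lem}\label{lem:cm}
There are two admissible fields that are not isomorphic over $F$, each generated by an element $\beta\in\Or$ with $\trd\beta=0$ and $\nrd\beta$ small.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:cube} there is a small integer of $F$ congruent to $1$ modulo $\fD$ whose conjugates all exceed $1$. Let $\fq_1$ be one of its prime factors. Repeating with $\fD\fq_1$ gives a second prime $\fq_2$. Consider monic polynomials $x^2+bx+c$ over $\Z_F$ that are Eisenstein at $\fq_1$ and irreducible modulo each prime dividing $\fD\fq_2$. These are congruence conditions modulo $\fD\fq_1^2\fq_2$. By Lemma~\ref{lem:cube} we can satisfy them with $b$ small, and then with $c$ small and $4c-b^2$ totally positive. The resulting CM field $E$ embeds in $B$ and has polynomially bounded discriminant. Since $E/F$ is ramified at a finite prime, $\Z_E$ embeds in every maximal order of $B$ by \cite[Theorem 3.3]{CF}. We take $\beta=\sqrt{b^2-4c}$. Exchanging $\fq_1$ and $\fq_2$ gives the second field.
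\end{proof}

\begin{lem}\label{lem:L}
For every admissible $E$, the number $(L'/L)(0,\chi_E)$ is polynomially bounded. It is $O(\log\Delta)$ for at least one of the two fields of Lemma~\ref{lem:cm}.
\end{lem}

\begin{proof}
The class number formula gives $L(0,\chi_E)\ge1/w_E$, where $w_E=O(n^2)$ is the number of roots of unity in $E$. The convexity bound and Cauchy's formula show that $L'(0,\chi_E)$ is polynomially bounded. This proves the first assertion.

Let $\Lambda$ be the completed $L$-function of $\chi_E$. For real $s\ge1$ we have $(\Lambda'/\Lambda)(s)=\sum_\rho\operatorname{Re}(s-\rho)^{-1}$, a sum of nonnegative terms over the zeros of $\Lambda$. By the functional equation, $-(L'/L)(0,\chi_E)=(\Lambda'/\Lambda)(1)+O(\log\Delta)$. Put $s_0=1+1/\log\Delta$. The same positivity for $\zeta_F$ gives $-(\zeta_F'/\zeta_F)(s_0)=O(\log\Delta)$, and comparing Dirichlet series we get $(\Lambda'/\Lambda)(s_0)=O(\log\Delta)$.

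Let $k$ be the compositum of the two fields, so that $\log d_k=O(\log\Delta)$. By \cite[Lemma 3]{Stark}, $\zeta_k$ has at most one zero, counted with multiplicity, within distance $1/(4\log d_k)$ of $1$. One of the two $L$-functions therefore has no zero there. For that one we have $|s_0-\rho|=O(|1-\rho|)$, hence $\operatorname{Re}(1-\rho)^{-1}=O(\operatorname{Re}(s_0-\rho)^{-1})$ for every $\rho$, and $(\Lambda'/\Lambda)(1)=O(\log\Delta)$.
\end{proof}

\section{Heights from CM points}\label{sec:heights}

\subsection{Stable norms.}
Let $Z$ be a curve of genus at least $2$ over $\bar\Q\subset\C$ and let $P\in Z(\bar\Q)$. We work over a number field $k$ over which both are defined and $Z$ has stable reduction, and we enlarge $k$ freely. For a place $v$ of $k$, the absolute value $|\cdot|_v$ extends a standard one on $\Q$, and $n_v=[k_v:\Q_v]/[k:\Q]$. A line $k\eta$ with a norm at each place has degree $\adeg(k\eta)=-\sum_vn_v\log\|\eta\|_v$. We put norms on the cotangent line $T_P^*Z$ and on $H^0(Z,\Omega^1)$ as follows.
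\begin{itemize}
\item If $v$ is finite, the unit balls are $P^*\omega_{\mathcal Z}$ and $H^0(\mathcal Z,\omega_{\mathcal Z})$, where $\omega_{\mathcal Z}$ is the dualising sheaf of the stable model $\mathcal Z$. The minimal regular model gives the same norms.
\item If $v$ is infinite, we uniformise $Z$ by the unit disc with coordinate $s$ vanishing at $P$, and we set $\|ds\|_v=1$ and $\|\omega\|_v^2=\frac i2\int_Z\omega\wedge\bar\omega$.
\end{itemize}
We define
\[
  h(Z,P)=\adeg T_P^*Z,\qquad \hF(Z)=\adeg\det H^0(Z,\Omega^1).
\]
The second number is the stable Faltings height. The lattice $H^0(\mathcal Z,\omega_{\mathcal Z})$ is that of the invariant differentials on the N\'eron model of the Jacobian, which extends the definition to genus $1$. By a theorem of Bost \cite[Appendix]{GR}, $\hF(Z)$ is at least $-C$ times the genus, for an absolute constant $C$.

\begin{lem}\label{lem:cover}
Let $\pi\colon Z'\to Z$ be a connected finite \'etale cover, let $P'$ be a point above $P$ and let $\eta\in T_P^*Z$. Then $\|\pi^*\eta\|_v\le\|\eta\|_v$, with equality if $v$ is infinite. If $\pi$ is Galois of degree $d$ and $v$ is finite, then $\|\pi^*\eta\|_v\ge|d|_v\|\eta\|_v$.
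\end{lem}

\begin{proof}
The case of infinite places is clear, so we work over the valuation ring of a finite place. Call a model semistable if its special fibre is reduced with only nodes as singularities. A dominant morphism of semistable models pulls back the dualising sheaf into the dualising sheaf. Indeed, by normality it suffices to check this at the generic points of the special fibre of the source. \'Etale locally the dualising sheaf of the target is generated by a form $dx$ or $dx/x$, and at such a generic point $x$ becomes a constant times a unit.

Let $\mathcal Z$ and $\mathcal Z'$ be the stable models. After enlarging $k$, there is a semistable model $\mathcal W$ of $Z'$ that maps to both \cite{Liu}. By the previous paragraph and the normality of $\mathcal Z'$, we have $H^0(\mathcal W,\omega^{\otimes3})=H^0(\mathcal Z',\omega^{\otimes3})$. Recall that $\omega^{\otimes3}$ is generated by its global sections on a stable curve. A section of $\omega_{\mathcal Z}^{\otimes3}$ of norm $1$ at $P$ pulls back to a section of $\omega_{\mathcal Z'}^{\otimes3}$, which has norm at most $1$ at $P'$. This is the first inequality.

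Assume that $\pi$ is Galois, with its automorphisms defined over $k$. Let $\mathcal N$ be the normalisation of $\mathcal Z$ in $Z'$. The map $\mathcal W\to\mathcal N$ is an isomorphism at each generic point of the special fibre of $\mathcal N$. There $\pi$ induces an extension of complete discrete valuation rings of degree dividing $d$, and of ramification index $1$ since the special fibres are reduced. By Lenstra's lemma \cite[Proposition 4.1.1]{Javanpeykar}, an extension of discrete valuation rings of characteristic zero, of degree $m$ and ramification index $e$, has different of valuation at most $e-1+e\ord(m)$, even when the residue field is imperfect. So the different divides $d$, that is, $d\,\omega_{\mathcal W}\subset\pi^*\omega_{\mathcal Z}$ at these points. Let $\sigma$ be a section of $\omega_{\mathcal Z'}^{\otimes3}$ of norm $1$ at $P'$. By normality, $d^3\sigma$ is a section of $\pi^*\omega_{\mathcal Z}^{\otimes3}$ on all of $\mathcal N$. Evaluating it at $P'$ gives the second inequality.
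\end{proof}

\subsection{The height of a CM point.}
Let $E$ be admissible, with fixed point $z_0\in\h$. For an ideal $\fa$, let $\Gamma^\sharp(\fa)\subset\Gamma(\fa)$ be the image of the group of units of $\Or$ that have positive norm and are congruent to $1$ modulo $\fa\Or$, and put $Z(\fa)=\Gamma^\sharp(\fa)\backslash\h$. This is a component of a Shimura curve for $B^\times$.

We use the following results of Yuan and Zhang \cite[Section 4.2 and Theorem 1.7]{YZ}; see also \cite[Section 1]{Yuan}. The Shimura curve of level $\hat\Or^\times$ carries an arithmetic Hodge bundle $\mathcal L$. For every integer $N\ge3$ prime to $\fD$, the pull-back of $\mathcal L$ to $Z(N)$ is the cotangent bundle, and its norms at the places not dividing $N$ are the ones defined above. Since $B$ is a division algebra, $\Z_E\subset\Or$, and no prime ramifies in both $E$ and $B$, the fibre of $\mathcal L$ at $z_0$ has degree
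\begin{equation}\label{eq:YZ}
  H_E=\frac1n\left(-\frac{L'(0,\chi_E)}{L(0,\chi_E)}+\frac12\log\frac{\Nm\fD}{d_{E/F}}\right),
\end{equation}
where $d_{E/F}=d_E/d_F^2$. The factor $1/n$ comes from our normalisation of degrees.

\begin{prop}\label{prop:cmheight}
Let $\Gamma'$ be a torsion-free Fuchsian group containing $\Gamma^\sharp(\fa)$. Then
\[
  h(\Gamma'\backslash\h,z_0)\le H_E+4\log\Nm\fa.
\]
\end{prop}

\begin{proof}
The \'etale maps $\Gamma'\backslash\h\leftarrow Z(N\fa)\to Z(N)$ identify the cotangent line of $\Gamma'\backslash\h$ at $z_0$ with the fibre of $\mathcal L$, independently of $N$. This is an isometry at the infinite places. Given a finite place $v$, choose $N\ge3$ prime to $v$ and to $\fa\fD$. The second map is Galois, and its degree divides $d=\#(\Or/\fa\Or)^\times$. Applying Lemma~\ref{lem:cover} to both maps gives $\|\cdot\|_v\ge|d|_v\|\cdot\|_{\mathcal L,v}$. Summing over $v$, the height is at most $H_E+\log d$, and $d\le\Nm(\fa)^4$.
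\end{proof}

\subsection{The Faltings height.}
Let $\omega=\sum_jp_js^j\,ds$ be a holomorphic differential on a Galois conjugate of $Y$, expanded in the disc coordinate at any point. By Lemma~\ref{lem:geometry}, the disc $|s|<2^{-n-3}$ embeds in the curve. Integrating over it gives
\begin{equation}\label{eq:arch}
  |p_j|\le2^{(n+4)(j+1)}\|\omega\|.
\end{equation}

\begin{thm}\label{thm:faltings}
If $Y_U$ has genus $g_U\ge1$, then $\hF(Y_U)=O(g_U\log\Delta)$.
\end{thm}

\begin{proof}
Only the upper bound needs a proof. We first find $2g-1$ distinct points $P_i\in Y$ with $h(Y,P_i)\le O(\log\Delta)$. By Lemmas~\ref{lem:cm} and~\ref{lem:L} we can choose $E$ with $H_E=O(\log\Delta)$. Let $F(\beta)$ be the other field of Lemma~\ref{lem:cm} and let $z_1$ be its fixed point. After conjugating $\beta$ by an element of $\Gamma$ we have $d(z_0,z_1)=O(\log\Delta)$, and $z_1\ne z_0$ because the two fields are not isomorphic.

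The elements $\alpha=m+\beta$ with $m\in\Z_F$ are distinct rotations about $z_1$. The points $\alpha z_0$ are thus distinct and lie in a ball of radius $O(\log\Delta)$. By Lemma~\ref{lem:geometry}(2), an orbit of $\Gamma$ meets this ball in a polynomially bounded number of points. By Lemma~\ref{lem:cube}, for every integer $j\ge1$ there are at least $j^n$ elements $m$ with all conjugates at most $64jd_F^{1/n}$ in absolute value. Small values of $m$ therefore give $2g-1$ distinct points $\alpha z_0$ of $Y$. For these, $\nrd\alpha=m^2+\nrd\beta$ is small, and $\alpha^{-1}\Gamma\alpha$ contains $\Gamma^\sharp(\fM\nrd\alpha)$. By Proposition~\ref{prop:cmheight},
\[
  h(Y,\alpha z_0)=h(\alpha^{-1}\Gamma\alpha\backslash\h,z_0)\le O(\log\Delta).
\]

A nonzero element of $V$ has only $2g-2$ zeros. We can therefore select $g_U$ of the $P_i$ such that pull-back followed by evaluation is an isomorphism $H^0(Y_U,\Omega^1)\to\bigoplus T^*_{P_i}Y$. Its determinant has norm at most $1$ at the finite places, because the map of Jacobians extends to the N\'eron models. At the infinite places it has norm at most $\Delta^{O(g_U)}$, by \eqref{eq:arch} and because the degree of $Y\to Y_U$ is at most $\#Q$. The product formula gives $\hF(Y_U)\le\sum h(Y,P_i)+O(g_U\log\Delta)$.
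\end{proof}

\subsection{A normalised parameter.}\label{subsec:param}
Now let $E$ be any admissible field and let $P\in Y$ be the image of $z_0$. By Lemma~\ref{lem:L} and Proposition~\ref{prop:cmheight}, we have $h(Y,P)\le\Delta^{O(1)}$. We construct a formal parameter at $P$ that will replace the variable $q$.

Let $m_1<\dots<m_g\le2g-2$ be the orders of vanishing at $P$ of the nonzero elements of $V$. Since $Y$ is not hyperelliptic, $m_1=0$ and $m_2=1$. For every formal parameter $t$ at $P$, the space $V$ has a unique \emph{echelon basis}
\begin{equation}\label{eq:echelon}
  \omega_i=t^{m_i}\Big(1+\sum_{j\ge1}c_{ij}t^j\Big)dt,\qquad c_{ij}=0\ \text{ if }\ m_i+j\in\{m_1,\dots,m_g\}.
\end{equation}
Up to a constant factor, the function $\varphi=d(\omega_{g-1}/\omega_g)/\omega_g$ does not depend on $t$. It has a pole of order $e=2m_g-m_{g-1}+1$ at $P$. We call $t$ \emph{adapted} if $t^e\varphi$ is constant. Adapted parameters are proportional to one another, and for each parameter $s$ there is a unique adapted one of the form $s+O(s^2)$.

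Some $c_{ij}$ with $i\le2$ and $j\le6g$ is nonzero. Otherwise $d(\omega_2/\omega_1)-\omega_1$, which has at most $4g-4$ poles, would vanish to order more than $6g$. It would be zero, and $\omega_1$ would be exact. For an adapted parameter, let $(i_0,j_0)$ be the first such pair in lexicographic order. Replacing $t$ by $t/\lambda$ multiplies $c_{ij}$ by $\lambda^j$, so this pair does not depend on the adapted parameter.

\begin{defn}
A parameter $t$ is \emph{normalised} if it is adapted and $c_{i_0j_0}=1$. We fix one, and for $q\in Q^1$ we write $M(q)$ for the matrix of $q^*$ on its echelon basis.
\end{defn}

We also need two archimedean quantities. Let $s=(z-z_0)/(z-\bar z_0)$, and define $\lambda\in\C^\times$ by $\lambda t=s+O(s^2)$. Let $\delta$ be the absolute value of the determinant formed by the coefficients of $s^{m_1},\dots,s^{m_g}$ in an orthonormal basis of $V$.

\begin{prop}\label{prop:coeffs}
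There is a number field $k_1\supset F$ of polynomially bounded degree that contains all the $c_{ij}$ and the entries of the $M(q)$. The height of $c_{ij}$ is at most $j\Delta^{O(1)}$. The heights of the entries of the $M(q)$, as well as $\log\delta$ and $\log|\lambda|$, are polynomially bounded.
\end{prop}

\begin{proof}
By (S3), the field $F(P)$ lies in the ray class field of $E$ modulo $\fM$, which has polynomially bounded degree. The curve $Y$, the action of $Q^1$ and some adapted parameter are defined over $F(P)$. We obtain $k_1$ by adjoining the $j_0$-th root needed to define $t$. We now work over a large field $k\supset k_1$.

Call a family $(x_v)$ of nonnegative reals \emph{moderate} if $\sum_vn_v\log\max(1,x_v)$ is polynomially bounded. Products of polynomially many moderate families are moderate. If $(x_v)$ is moderate and $\sum n_v\log x_v\ge-\Delta^{O(1)}$, then $(1/x_v)$ is moderate.

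Call a family of power series $f_v=1+\sum_{j\ge1}b_{j,v}s^j$ moderate if $|b_{j,v}|_v\le R_v^j$ for a moderate family $R_v\ge1$. Let $m$ be a nonzero polynomially bounded integer. Moderate families of series are stable under the operations
\[
  (f,f_1)\mapsto ff_1,\qquad f\mapsto f^{1/m},\qquad f\mapsto f+sf'/m,\qquad (f,f_1)\mapsto f(sf_1(s)),
\]
and under inversion of $sf(s)$ for composition. Indeed, at a finite place one can replace $R_v$ by $R_v/|m|_v^2$, because $(1+m^2s)^{1/m}\in\Z[[s]]$. At an infinite place the result is holomorphic and bounded by an absolute constant on a disc of radius $c/R_v$, with $c>0$ absolute, and Cauchy's estimates apply.

\emph{Step 1: local parameters.} At each place we choose an orthonormal basis of differentials, meaning a basis of the unit ball if $v$ is finite, and a parameter $s_v$. At an infinite place $s_v$ is the disc coordinate. At a finite place it is a coordinate along the section $P$ of the minimal regular model, which is smooth along that section. Write the basis as $\sum_jp_{ij,v}s_v^j\,ds_v$. By integrality and by \eqref{eq:arch},
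\begin{equation}\label{eq:good}
  \|ds_v\|_v=1\quad\text{and}\quad|p_{ij,v}|_v\le R_v^{j+1}\ \text{ for a moderate family }R_v.
\end{equation}

\emph{Step 2: the determinant.} Let $A_v$ be the $g\times g$ matrix $(p_{i\,m_j,v})$ and let $\delta_v=|\det A_v|_v$. By \eqref{eq:good}, the family $(\delta_v)$ is moderate. Taking the coefficients of index $m_1,\dots,m_g$ defines an isomorphism
\[
  \det H^0(Y,\Omega^1)\longrightarrow(T_P^*Y)^{\otimes\kappa},\qquad\kappa=\sum_i(m_i+1)\le2g^2,
\]
which does not depend on the parameter and has norm $\delta_v$ at $v$. By the product formula and Bost's inequality,
\[
  \sum_vn_v\log\delta_v=\hF(Y)-\kappa\,h(Y,P)\ge-\Delta^{O(1)}.
\]
Hence $(1/\delta_v)$ is moderate, and so are the entries of $A_v^{-1}$. The echelon basis for $s_v$ is obtained from the orthonormal basis by applying $A_v^{-1}$. The series $\omega_i/(s_v^{m_i}ds_v)$ attached to it are therefore moderate. This step applies to any family of parameters satisfying \eqref{eq:good}.

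\emph{Step 3: adapted parameters.} Let $t_v=s_v+O(s_v^2)$ be adapted, and put $m=m_g-m_{g-1}$. For the echelon basis attached to $s_v$ we have $\omega_{g-1}/\omega_g=s_v^{-m}f$ and $\omega_g=s_v^{m_g}f_1\,ds_v$ with $f,f_1$ moderate, and
\[
  t_v=s_v\,\big((f-s_vf'/m)/f_1\big)^{-1/e}.
\]
So $t_v/s_v$ is moderate as a series in $s_v$, and $s_v/t_v$ is moderate as a series in $t_v$. Substituting, the same estimates show that $(t_v)$ satisfies \eqref{eq:good}. By Step 2, the coefficients $c_{ij,v}$ of the echelon basis for $t_v$ satisfy $|c_{ij,v}|_v\le R_v^j$ for a moderate family $R_v$. Moreover the transition matrices between this basis and the orthonormal one have moderate entries, in both directions.

\emph{Step 4: scaling.} Write $t_v=\lambda_vt$, so that $c_{ij}=\lambda_v^jc_{ij,v}$. From $c_{i_0j_0}=1$ we get $|\lambda_v|_v^{-1}\le R_v$, which is moderate. Since $|\lambda_v|_v=1/\|dt\|_v$, we have $\sum n_v\log|\lambda_v|_v=h(Y,P)\le\Delta^{O(1)}$, so $|\lambda_v|_v$ is moderate too. The inequality $|c_{ij}|_v\le(R_v|\lambda_v|_v)^j$ now bounds the height of $c_{ij}$.

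An automorphism of $Y$ is an isometry on differentials at every place. The echelon bases for $t$ and $t_v$ differ by the factors $\lambda_v^{m_i+1}$. By Step 3 the entries of $M(q)$ are moderate, that is, of polynomially bounded height.

Finally, $\delta_v=\delta$ and $|\lambda_v|_v=|\lambda|$ for every $v$ extending the given embedding of $k_1$ in $\C$. These places have total weight at least $1/[k_1:\Q]$. As $\delta_v^{\pm1}$ and $|\lambda_v|_v^{\pm1}$ are moderate, $\log\delta$ and $\log|\lambda|$ are polynomially bounded.
\end{proof}

\section{Descent to the canonical model}\label{sec:descent}

Since $X$ is connected, restriction to $Y$ embeds $F(X)$ in $\C(Y)$. In this section we describe the subfield $F(X_U)$ in terms of $V$ and the action of $Q^1$ on it.

\subsection{Rigidity.}

\begin{lem}\label{lem:rigid}
Let $\phi$ be an isomorphism from $Y$ to a component of $X(\C)$ that commutes with $Q^1$. Then $\phi$ is the right translation by an element of $U(\fN)$.
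\end{lem}

\begin{proof}
The groups uniformising the two components are torsion-free commensurable subgroups of $G_+$. So $\phi$ lifts to an isometry of $\h$ that commensurates $\Gamma$, and such an isometry lies in $G_+$ \cite[Section 8.4]{MR}. Hence there is $r\in\hat G$ such that $\phi[z,1]=[z,r]$ for all $z$, and
\[
  G_+\cap U(\fM)=G_+\cap rU(\fM)r^{-1}.
\]
Let $\tilde U=\prod\tilde U_\fp$ be the preimage of $U(\fM)$ in $\hat B^1$. The open subgroups $\tilde U$ and $r\tilde Ur^{-1}$ have the same intersection with the dense subgroup $B^1$, so they are equal. For $\fp\nmid\fD$, the normaliser of $\tilde U_\fp$ in $\PGL_2(F_\fp)$ preserves the finite nonempty set of vertices of the Bruhat--Tits tree fixed by $\tilde U_\fp$. It is thus compact, and as it contains the maximal compact subgroup $K_\fp$, it equals $K_\fp$. This shows that $r\in K$.

For $q\in Q^1$ we have $[z,qr]=[z,rq]$ for all $z$. Taking $z$ with trivial stabiliser in $G_+$, we see that $r$ centralises $Q^1$ in $Q$.

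Let $\fp\mid\fN$ and let $x\in\Or_\fp^1$. By \eqref{eq:centre}, the commutator $rxr^{-1}x^{-1}$ is a scalar modulo $\fM$, and this scalar has square $1$ as one sees by taking norms. Therefore $rx^2r^{-1}\equiv x^2$ modulo $\fM$. Let $\varpi$ be a uniformiser of $F_\fp$ and let $w\in\Or_\fp$ have trace zero. The unit $\nrd(1+2\varpi w)=1+4\varpi^2\nrd(w)$ is a square, so we may take $x$ proportional to $1+2\varpi w$. Then $x^2$ is a scalar plus a unit multiple of $4\varpi w$, and $r$ fixes $4\varpi w$ modulo $\fM$. Every element of $2\Or_\fp$ is a scalar plus such a $w$. So $r$ acts trivially on $\Or_\fp$ modulo $\fM/(8\fp)$, and in particular modulo $\fN$.
\end{proof}

\subsection{Intrinsic functions.}\label{subsec:functions}
Let $\eta$ be a nonzero meromorphic differential on a connected open subset of $Y$, and let $\partial$ be the derivation defined by $df=(\partial f)\eta$. The Wronskian of a basis of $V$ is not identically zero. By Cramer's rule there are unique meromorphic functions $a_j(\eta)$ and $b_{q,j}(\eta)$, for $0\le j<g$ and $q\in Q^1$, such that
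\begin{equation}\label{eq:ode}
  \partial^g\Big(\frac\omega\eta\Big)=\sum_{j<g}a_j(\eta)\,\partial^j\Big(\frac\omega\eta\Big),\qquad
  \frac{q^*\omega}\eta=\sum_{j<g}b_{q,j}(\eta)\,\partial^j\Big(\frac\omega\eta\Big)
\end{equation}
for all $\omega\in V$. The solutions of the first equation are exactly the functions $\omega/\eta$.

We will use the following remark twice. Let $Y'$ be a component of $X(\C)$. A local isomorphism from $Y$ to $Y'$ that pulls back $H^0(Y',\Omega^1)$ to $V$ is induced by a linear map between the canonical embeddings. Since neither curve is hyperelliptic, it extends to an isomorphism $Y\to Y'$.

\begin{lem}\label{lem:nonconstant}
The functions $a_j(\eta)$ are not all constant.
\end{lem}

\begin{proof}
Suppose they are, and write $\eta=d\zeta$ on a small disc. Then all small translations in $\zeta$ preserve $V$. They extend to infinitely many automorphisms of $Y$, which is impossible.
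\end{proof}

The Wronskian of a basis of $V$ is a section $W$ of $(\Omega^1)^{\otimes\nu}$, where $\nu=g(g+1)/2$. Using Lemma~\ref{lem:nonconstant} twice, we define a function $\xi$ as follows.
\begin{enumerate}
\item Let $\eta_0$ be a local $\nu$-th root of $W$.
\item Let $\eta_1=d\log a_j(\eta_0)$, for the first $j$ such that $a_j(\eta_0)$ is not constant.
\item Let $\xi$ be the first nonconstant function among the $a_j(\eta_1)$.
\end{enumerate}
A change of basis or of root multiplies $\eta_0$ by a constant $c$, and $a_j(\eta_0)$ by $c^{j-g}$. So $\eta_1$ and $\xi$ are defined on all of $Y$ and involve no choice. We abbreviate $a_j=a_j(d\xi)$ and $b_{q,j}=b_{q,j}(d\xi)$.

The construction is algebraic, and we can start it from a basis of $H^0(X,\Omega^1)$ over the field of constants of $X$. Then $\eta_0$ is defined over a radical extension of $F(X)$, and $\eta_1$ is equal to its conjugates over $F(X)$. It follows that $\xi$, $a_j$ and $b_{q,j}$ lie in $F(X)$, and that \eqref{eq:ode} holds with $\eta=d\xi$ on every component of $X(\C)$. As no choice is involved, every $r\in Q$ satisfies
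\begin{equation}\label{eq:action}
  r^*\xi=\xi,\qquad r^*a_j=a_j,\qquad r^*b_{q,j}=b_{rqr^{-1},j},
\end{equation}
where $(r^*f)(x)=f(xr)$. The point is that \eqref{eq:action} gives the action of all of $Q$, including the elements that do not preserve $Y$.

\begin{prop}\label{prop:descent}
Let $\mathcal F\subset F(X)$ be the field generated over $F$ by $\xi$, the $a_j$ and the $b_{q,j}$. Then $F(X_U)$ is the subfield of $\mathcal F$ fixed by $U/U(\fM)$.
\end{prop}

\begin{proof}
The field $F(X_U)$ is the subfield of $F(X)$ fixed by $U/U(\fM)$, so it suffices to show that $\mathcal F$ contains $F(X_{U(\fN)})$. Let $x\in Y$ be a point with $\xi(x)$ transcendental. Evaluation at $x$ is an $F$-embedding $F(X)\to\C$, and every $F$-embedding is the evaluation at a point of $X(\C)$. By Galois theory, we must show that if $x'\in X(\C)$ induces the same embedding of $\mathcal F$ as $x$, then $x$ and $x'$ have the same image in $X_{U(\fN)}$.

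Let $Y'$ be the component of $x'$. The function $\xi$ is a local coordinate at $x$ and at $x'$, so there is a local isomorphism $\phi$ sending $x$ to $x'$ with $\xi\circ\phi=\xi$. The field $\mathcal F$ is algebraic over $F(\xi)$, hence stable under $d/d\xi$. Each of its elements therefore has the same Taylor expansion in $\xi$ at $x$ and at $x'$. In particular $\phi$ preserves the $a_j$ and the $b_{q,j}$. By the first equation in \eqref{eq:ode}, $\phi$ pulls back $H^0(Y',\Omega^1)$ to $V$, so it extends to an isomorphism $Y\to Y'$. By the second, it commutes with $Q^1$ on differentials, hence on the canonical curves. We conclude with Lemma~\ref{lem:rigid}.
\end{proof}

\section{Algorithms}\label{sec:algos}

\subsection{The input.}
The rings $\Z_F\subset\Or$ are given by $\Z$-bases and multiplication tables. We assume that their bit size is polynomially bounded; otherwise the running time is also polynomial in that size. We fix a splitting of $B$ over a real extension of $F$ of degree at most $2$. The group $Q$ is represented by its action on the finite ring $\Or/\fM\Or$, whose cardinality is polynomially bounded. It is generated by the units of this ring and by local uniformisers at the primes dividing both $\fD$ and $\fM$, and $Q^1$ is the image of the units of norm $1$. The group $U$ is given by its image in $K/U(\fN)$. All these finite groups can be listed in polynomial time. The only integers that we factor are polynomially bounded.

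\subsection{Approximating the differentials.}\label{subsec:numerics}
We identify $\h$ with the unit disc through $s=(z-z_0)/(z-\bar z_0)$. Let $R=O(\log\Delta)$ exceed the diameter of $Y$ by at least $1$. Let $D$ be the ball of hyperbolic radius $R$ centred at $0$, and put
\[
  S=\{\gamma\in\Gamma: d(0,\gamma0)\le2R\}.
\]
By Lemma~\ref{lem:enum} we can list $S$ in polynomial time. Let $\mathcal H$ be the Hilbert space of square-integrable holomorphic differentials on $D$. With $\varrho=\tanh(R/2)$, it has the orthonormal basis $\mathbf e_j=\sqrt{(j+1)/\pi}\,\varrho^{-j-1}s^j\,ds$. We view $V$ as a subspace of $\mathcal H$, on which
\begin{equation}\label{eq:norms}
  \|\omega\|_Y^2\le\|\omega\|_D^2\le\#S\cdot\|\omega\|_Y^2.
\end{equation}
For a holomorphic differential $f$ on the unit disc, we measure its lack of invariance by
\[
  \mathcal E(f)=\sum_{\gamma\in S}\|\gamma^*f-f\|_D^2.
\]

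\begin{lem}\label{lem:stable}
There is a polynomially bounded $C_1\ge2$ with the following property: for every such $f$ there is $\omega\in V$ with $\|f-\omega\|_D^2\le C_1\mathcal E(f)$.
\end{lem}

\begin{proof}
Let $\psi_0\colon\h\to[0,1]$ be a smooth function supported in $D$, equal to $1$ on the ball of radius $R-1$, and with gradient at most $2$. Then $\sum_{\gamma\in\Gamma}\psi_0\circ\gamma\ge1$. The function $\psi=\psi_0/\sum_\gamma\psi_0\circ\gamma$ has gradient $O(\#S)$, and $\sum_\gamma\psi\circ\gamma=1$. The sum $\eta=\sum_{\gamma\in\Gamma}\gamma^*(\psi f)$ is a smooth form of type $(1,0)$ on $Y$. On $D$ only the elements of $S$ contribute, and we have
\[
  \eta-f=\sum_{\gamma\in S}(\psi\circ\gamma)(\gamma^*f-f),\qquad d\eta=\sum_{\gamma\in S}d(\psi\circ\gamma)\wedge(\gamma^*f-f).
\]
So $\|\eta-f\|_D^2$ and $\|d\eta\|_Y^2$ are at most $\Delta^{O(1)}\mathcal E(f)$. By Hodge theory, $\eta=\omega+\partial u$ with $\omega\in V$ and $u$ a smooth function, where $\partial u$ now denotes the part of type $(1,0)$ of $du$. Up to a constant factor, $d\eta$ is the Laplacian of $u$ times the area form. Lemma~\ref{lem:geometry}(3) gives $\|\partial u\|_Y=O(\|d\eta\|_Y)$, and $\|\partial u\|_D^2\le\#S\cdot\|\partial u\|_Y^2$.
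\end{proof}

\begin{prop}\label{prop:projector}
Let $\Pi$ be the orthogonal projector from $\mathcal H$ to $V$. For every $b\ge1$, one can compute a finite matrix within $2^{-b}$ of $\Pi$ in operator norm, in time $(\Delta b)^{O(1)}$.
\end{prop}

\begin{proof}
Let $\eps=2^{-b}/(8C_1)$. Let $\omega=\sum p_js^j\,ds\in V$ with $\|\omega\|_D=1$. By \eqref{eq:arch} applied at every point, $(1-|s|^2)|\omega/ds|\le2^{n+4}$, so Cauchy's estimates give
\begin{equation}\label{eq:growth}
  |p_j|=O(2^n(j+1)).
\end{equation}
The balls $\gamma D$ with $\gamma\in S$ lie in a disc $|s|\le1-\Delta^{-O(1)}$. There is thus an integer $J\le b\,\Delta^{O(1)}$ such that the truncation $\omega_J$ of $\omega$ to its first $J$ terms satisfies $\|\omega-\omega_J\|_D\le\eps$ and $\mathcal E(\omega_J)\le\eps^2$.

Let $A$ be the matrix of the hermitian form $\mathcal E$ on $\mathbf e_0,\dots,\mathbf e_{J-1}$. The truncations form a subspace of dimension $g$ on which $\mathcal E(f)\le2\eps^2\|f\|_D^2$. Its orthogonal complement in the span of these $\mathbf e_j$ is orthogonal to $V$, so there $\mathcal E(f)\ge\|f\|_D^2/C_1$ by Lemma~\ref{lem:stable}. Hence $A$ has $g$ eigenvalues at most $2\eps^2$, and the others are at least $1/C_1$. Let $\Pi'$ be the projector on the span of the first $g$ eigenvectors. By Lemma~\ref{lem:stable} again, unit vectors in this span are within $\sqrt{2C_1}\,\eps$ of $V$. Both spaces have dimension $g$, so $\|\Pi'-\Pi\|\le\sqrt{2C_1}\,\eps$. Moreover $\|(1+A/\eps)^{-1}-\Pi'\|\le C_1\eps$.

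It remains to approximate $(1+A/\eps)^{-1}$. The form $\gamma^*\mathbf e_j$ is an explicit multiple of $d(\gamma(s)^{j+1})$, and the Taylor coefficients of $\gamma(s)^{j+1}$ are bounded by $1$. The entries of $A$ are therefore sums of explicit series converging like the powers of $\varrho^2$, where $1/(1-\varrho)$ is polynomially bounded. Since $1+A/\eps\ge1$, the inversion is stable.
\end{proof}

\subsection{Exact expansions.}

\begin{algo}[Expansions at a CM point]\label{algo:exp}
\mbox{}
\begin{itemize}
\item Input: $\Or$, $\fN$ and a polynomially bounded integer $J_0$.
\item Output: the $m_i$, the $c_{ij}$ for $j\le J_0$ and the $M(q)$ for $q\in Q^1$, over an explicit number field $k\supset F$.
\end{itemize}
\begin{enumerate}
\item Find an admissible field $E$ and its fixed point $z_0$.
\item List the $\gamma\in\Gamma(1)$ with $d(z_0,\gamma z_0)\le2R$, together with their images in $Q$.
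\item Approximate $\Pi$. Deduce $g$, the $m_i$ and the echelon basis for $s$.
\item Approximate the adapted parameter $s+O(s^2)$ and its echelon basis. Find $(i_0,j_0)$ and rescale to a normalised parameter $t$.
\item Approximate the matrices $M(q)$.
\item Recognise the $c_{ij}$ and the entries of the $M(q)$ as algebraic numbers.
\end{enumerate}
\end{algo}

\begin{prop}\label{prop:exp}
Algorithm~\ref{algo:exp} can be carried out in deterministic polynomial time.
\end{prop}

\begin{proof}
We go through the steps, and show that a polynomially bounded number of bits of precision and of terms suffices.

(1) Conjugating by $\Gamma$, we may assume that the fixed point of an element $\beta$ from Lemma~\ref{lem:cm} lies within distance $R$ of $i\in\h$. Then $\beta$ appears in a list produced by Lemma~\ref{lem:enum}. Each element of trace zero in this list generates a CM field of polynomially bounded discriminant. We compute the rings of integers of these fields and test the other two conditions.

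(2) This is Lemma~\ref{lem:enum}. Every element of $Q^1$ has a representative in the list, since $R$ exceeds the diameter of $Y$.

(3) Consider the matrix whose rows are the coordinates on the $\mathbf e_j$ of a basis of $V$ that is orthonormal in $\mathcal H$. Its columns have norm at most $1$, its pivot columns have indices $m_1,\dots,m_g$, and the principal minors of $\Pi$ are the Gram determinants of its columns. The minor indexed by $m_1,\dots,m_i,m$ is thus zero for $m_i<m<m_{i+1}$, and for all $m>m_g$ when $i=g$. For $m=m_{i+1}$ it is at least the minor indexed by $m_1,\dots,m_g$. By \eqref{eq:norms} the latter is at least $\delta^2\exp(-\Delta^{O(1)})$, hence at least $\exp(-\Delta^{O(1)})$ by Proposition~\ref{prop:coeffs}. We can therefore find $g$ and the $m_i$ with certainty. The vectors $\Pi\mathbf e_{m_i}$ form a basis of $V$, and we put it in echelon form by inverting the corresponding submatrix of $\Pi$, which loses polynomially many bits.

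(4) The change of parameter consists of a bounded number of operations on truncated power series with leading coefficient $1$, followed by a unitriangular change of basis. Each loses polynomially many bits. In the adapted parameter, the coefficients preceding the one of index $(i_0,j_0)$ are zero, and that one is $\lambda^{-j_0}$. By Proposition~\ref{prop:coeffs} it can be distinguished from zero. We then choose any $j_0$-th root.

(5) Let $\gamma$ from step (2) represent $q$. The matrix $M(q)$ is read from the first $2g-1$ coefficients of the forms $(\gamma^{-1})^*\omega_i$. We obtain them by re-expanding $\omega_i$ at $\gamma^{-1}(0)$. As $\|\omega_i\|_D\le\exp(\Delta^{O(1)})$ by the previous steps and $|\gamma^{-1}(0)|\le1-\Delta^{-O(1)}$, the bound \eqref{eq:growth} shows that polynomially many terms suffice.

(6) Let $\alpha_1,\dots,\alpha_l$ be the numbers to be recognised, together with a generator of $F$. By Proposition~\ref{prop:coeffs}, their heights and the degree of the field $k$ they generate are polynomially bounded. The minimal polynomial of an algebraic number can be recovered from an approximation, with precision and time polynomial in bounds for its degree and height \cite{KLL}. We apply this to each $\alpha_i$, and to $\sum_im^i\alpha_i$ for polynomially many integers $m$. At most $l[k:\Q]^2$ values of $m$ fail to give a generator of $k$, so a sum of maximal degree is a generator. We express each $\alpha_i$ in $k$ by factoring its minimal polynomial over $k$ \cite{Lenstra} and comparing approximations.
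\end{proof}

\subsection{The equation.}

\begin{algo}[Canonical model]\label{algo:model}
\mbox{}
\begin{itemize}
\item Input: $\Or$, $\fN$ and $U$.
\item Output: generators $\xi,y$ of $F(X_U)$ over $F$, given by their expansions at $P$, and an irreducible $\Phi\in F[x,y]$ vanishing on them.
\end{itemize}
\begin{enumerate}
\item Run Algorithm~\ref{algo:exp}.
\item Compute the expansions in $k((t))$ of $\xi$ and of the functions $a_j,b_{q,j}$ of Section~\ref{subsec:functions}. Call the latter $f_1,\dots,f_l$.
\item For all integers $m,m'$ in a sufficiently large polynomially bounded range, use \eqref{eq:action} to compute the expansion of
\[
  y_{m,m'}=\prod_{r\in U/U(\fM)}\Big(m'-\sum_{i=1}^lm^i\,r^*f_i\Big),
\]
and find its minimal polynomial over $F(\xi)$.
\item Let $y$ be one of the $y_{m,m'}$ of largest degree. Return $\xi$, $y$ and the primitive multiple $\Phi\in F[x][y]$ of its minimal polynomial.
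\end{enumerate}
\end{algo}

\subsection{Complexity analysis.}
We can now prove the main result, which contains Theorem~\ref{thm:intromodel}.

\begin{thm}\label{thm:model}
Algorithm~\ref{algo:model} is correct. It runs in deterministic time $\Delta^{O(1)}$, and gives the expansions of $\xi$ and $y$ at the CM point $P$ to any polynomially bounded order.
\end{thm}

\begin{proof}
We first bound degrees. Let $\eta$ be a meromorphic differential with polynomially many zeros and poles, counted with multiplicity. In \eqref{eq:ode}, the function $\partial^j(\omega/\eta)$ has poles only at the zeros of $\eta$, of order at most $(j+1)(1+\ord\eta)$. By Cramer's rule, the $a_j(\eta)$ and $b_{q,j}(\eta)$ have polynomially bounded degree. We apply this to $\eta_0$, on the cover of degree at most $\nu$ where it is single-valued, then to $\eta_1$, then to $d\xi$. It follows that all the functions in the algorithm have polynomially bounded degree on $Y$. The field of constants of $X$ is contained in $F(P)$, so $[F(X):F(\xi)]$ and the bidegrees of the minimal polynomials are polynomially bounded too.

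Next we prove correctness. The $y_{m,m'}$ lie in $F(X_U)$. For all but polynomially many $m$, the element $\theta=\sum m^if_i$ generates $\mathcal F$ over $F(\xi)$. Fix such an $m$ and consider $\prod_r(T-r^*\theta)\in F(X_U)[T]$. By Proposition~\ref{prop:descent}, distinct $F(\xi)$-embeddings of $F(X_U)$ send it to polynomials without common roots. Its value at $T=m'$ therefore generates $F(X_U)$ over $F(\xi)$, for all but polynomially many $m'$. So $F(X_U)=F(\xi,y)$.

Finally we bound the cost. A nonzero function of degree $d$ has order at most $d$ in absolute value at $P$. Polynomially many terms thus decide whether one of our functions is zero or constant, and a division loses only polynomially many terms. For $\eta_0$ we may drop the leading constant of $W$ and work in $k((t^{1/\nu}))$. Steps (2) and (3) consist of a bounded number of stages. Each stage computes iterated derivatives, determinants, products, quotients or roots of truncated series over $k$, in time polynomial in the size of its input. So a polynomially bounded $J_0$ suffices in step (1). An $F$-linear relation among polynomially many monomials $\xi^iy^j$ of polynomially bounded degree holds in $F(X)$ as soon as it holds to a polynomially bounded order at $P$. The minimal polynomials are therefore found by linear algebra over $\Q$.
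\end{proof}

\section{Applications}

\subsection{Ring class fields.}

\begin{proof}[Proof of Corollary~\ref{cor:classfield}]
Choose a real place $\tau$ of $F$. By Lemma~\ref{lem:cube} there is $a\in\Z_F$, congruent to $1$ modulo the relative discriminant of $E/F$, positive at $\tau$, negative at the other real places, and with all conjugates at most $d_E^{O(1/n)}$ in absolute value. We find it by listing the integers of $F$ in a ball, as in Lemma~\ref{lem:enum}. Let $B=E\oplus Ej$, with $j^2=a$ and $jx=\bar xj$ for $x\in E$. This algebra is split at $\tau$ and ramified at the other real places, so it is a division algebra. Its discriminant divides $a$, because $a$ is a local norm at the primes that ramify in $E$. We compute a maximal order $\Or$ containing $\Z_E\oplus\Z_Ej$ by \cite{IR}. Take $\fN=\ff$ and $U=U(\ff)$, and replace $\Delta$ by a large enough fixed power of $d_E\Nm\ff$. Then $E$ is admissible, and we run Algorithm~\ref{algo:model} with this field.

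Since $E$ is inert at the primes dividing $\fD$, the preimage of $K$ in $\hat E^\times$ is $\hat F^\times\hat\Z_E^\times$. By \eqref{eq:centre}, the preimage of $U$ is $\hat F^\times(\hat\Z_F+\ff\hat\Z_E)^\times$. By (S3), the field we want is the compositum of $E$ with the residue field of $X_U$ at the image of $P$.

To compute this residue field, let $x\in\{\xi,1/\xi\}$ be regular at $P$. Multiply $y$ by an element of $F[x]$ so that it becomes integral over $F[x]$, of degree $l$ and discriminant $\mathsf d(x)$. The integral closure of $F[x]$ lies between $F[x,y]$ and $\mathsf d^{-1}F[x,y]$. It is therefore generated as an $F$-algebra by functions $\Psi(x,y)/\mathsf d(x)$ with $\deg_x\Psi\le\deg\mathsf d+1$ and $\deg_y\Psi<l$. By linear algebra on the expansions, we find an $F$-basis of the functions of this form that are regular at $P$. Their values at $P$ are explicit elements of $k$, and they generate the residue field.
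\end{proof}

\subsection{Bounds in terms of the genus.}\label{subsec:eichler}
Let $U$ come from an Eichler order of level $\fN_0$, so that $\fN=\fD\fN_0$, and let $\mu$ be the area of $Y_U$. The inequality $\Delta\le(g_U+2)^{O(1)}$ follows from three known facts.
\begin{itemize}
\item The reduced norm shows that the norm one group of the order has index at most $2^nh_F$ in $G_+\cap U$, where the class number satisfies $h_F\le\zeta(3/2)^nd_F^{3/4}$ by Minkowski's bound. With \eqref{eq:area} this gives $\Delta^{1/4}\le2^{O(n)}\mu$.
\item By an estimate of Chinburg and Friedman, every arithmetic Fuchsian group of co-area $\mu$ satisfies $n=O(\log(2+\mu))$; see \cite[Lemma 3.3]{BGLS}.
\item For congruence groups, Zograf's inequality and the bound $3/16$ give $\mu=O(g_U+1)$; see \cite{LMR}.
\end{itemize}
For Eichler orders, Algorithm~\ref{algo:model} therefore runs in time polynomial in the genus. Together with Theorem~\ref{thm:faltings} and the fact that the components of $X_U$ are Galois conjugate, this also completes the proof of Theorem~\ref{thm:introheight}.

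\end{document}
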